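# Bowen's entropy-conjugacy conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1973 Bowen conjectured that mixing shifts of finite type with equal entropy become topologically conjugate after sets of smaller entropy are removed. We disprove this by showing that the left ideal class is an invariant of entropy-conjugacy. With a theorem of Boyle, Buzzi and McGoff, this classifies mixing shifts of finite type up to entropy-conjugacy. We also prove that entropy-conjugacy is transitive for arbitrary homeomorphisms of compact metric spaces, extend the classification to mixing sofic shifts, and show that entropy conjugacies between hyperbolic automorphisms of the 2-torus are affine.

## 1. Introduction

A *system* $(X,f)$ is a homeomorphism of a compact metric space. Bowen [B1] defined a dimension-like entropy $h(E)$ for every set $E\subset X$; we recall it in §2. Call $E$ *small* if $h(E)<h(X)$.

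**Definition** [B1]. An *entropy conjugacy* from $(X,f)$ to $(Y,g)$ is a homeomorphism $\varphi:X'\to Y'$ with $\varphi f=g\varphi$, where $X'\subset X$ and $Y'\subset Y$ are Borel sets with small complements, $fX'\subset X'$ and $gY'\subset Y'$.

Bowen showed that entropy-conjugate systems have equal topological entropy. He conjectured the converse for mixing shifts of finite type (SFTs).

Every mixing SFT is conjugate to the edge shift $X_A$ of a primitive nonnegative integer matrix $A$. Let $\lambda$ be the Perron eigenvalue of $A$ and $\ell$ a positive left eigenvector. Put
$$M(A)=\sum_v \mathbb Z[1/\lambda]\,\ell_v\subset\mathbb R .$$
Shifts $X_A,X_B$ of entropy $\log\lambda$ have the same *left ideal class* if $M(B)=cM(A)$ for some $c>0$. When the eigenvectors are scaled to have entries in $\mathbb Z[\lambda]$, this is the usual equivalence of ideals of $\mathbb Z[1/\lambda]$ [BMT].

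### Previous results

Adler and Marcus [AM] showed that mixing SFTs of equal entropy are topologically conjugate on their doubly transitive points, but the discarded set is not small. Salo [S] showed that removing only the periodic points creates no new conjugacies. To my knowledge, the best result on Bowen's conjecture is the following.

**Theorem** (Boyle–Buzzi–McGoff [BBM, Theorem 1]). *Mixing SFTs with the same entropy and the same left ideal class are entropy-conjugate.*

That paper leaves open both Bowen's conjecture and the question of whether entropy-conjugacy is transitive. We settle both.

### New results

**Theorem A.** *Two mixing SFTs of positive entropy are entropy-conjugate if and only if they have the same entropy and the same left ideal class. In particular, the edge shifts of*
$$A_1=\begin{pmatrix}3&2\\2&1\end{pmatrix},\qquad A_2=\begin{pmatrix}3&1\\4&1\end{pmatrix}$$
*are mixing, have entropy $\log(2+\sqrt5)$, and are not entropy-conjugate. There are arbitrarily large finite families of mixing SFTs of equal entropy, no two of which are entropy-conjugate.*

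The "if" direction is the theorem of [BBM]. The rest is new.

**Theorem B.** *Entropy-conjugacy is an equivalence relation on all systems of positive, possibly infinite, entropy.*

**Corollary C.** *Two mixing sofic shifts of positive entropy are entropy-conjugate if and only if they have the same entropy and their left Fischer covers have the same left ideal class.*

**Theorem D.** *Let $T$ and $S$ be hyperbolic toral automorphisms, and suppose that $T$ has one-dimensional stable space. Every entropy conjugacy from $T$ to $S$ is the restriction of an affine conjugacy. In particular, hyperbolic automorphisms of $\mathbb T^2$ are entropy-conjugate if and only if they are conjugate in $GL_2(\mathbb Z)$.*

Salo [S, Question 1] asked whether entropy becomes a complete conjugacy invariant of mixing SFTs once the eventually periodic points are removed. The points with eventually periodic forward tail form a set of entropy zero, by Lemma 2.1. So for this meaning of "eventually periodic", Theorem A answers no. We do not treat the variant that removes every point with either tail eventually periodic.

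### Method

Kelly and McGoff [KM] construct Borel entropy conjugacies for Markov multi-maps. They close up a set of coded orbits to obtain a joint system. They then use coding and avoiding words to confine the non-injectivity of its two projections to a set of lower entropy.

We use a coding-word argument of this kind for Corollary C. For Theorem A we start from an arbitrary entropy conjugacy. Its exceptional set is captured by a sparse list of words, and there is a subshift of nearly full entropy that avoids the list (§3). Long words of this subshift resemble coding words: each determines a coordinate of the image. This forces the conjugacy to match a whole stable leaf with a stable leaf. Counting homoclinic points then shows that it multiplies the leaf measure by a constant (§5), and that measure determines the ideal class.

For Theorem B we close up the graph of the conjugacy and estimate entropy in the resulting joint system (§7). The closed graph and uniform continuity near compact sets are also used in [S].

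## 2. Bowen entropy

Let $B_n(x,\varepsilon)=\{y: d(f^ix,f^iy)<\varepsilon \text{ for } 0\le i<n\}$. Define $h(E,\varepsilon)$ as the infimum of the $s>0$ for which $E$ has countable covers by balls $B_{n_i}(x_i,\varepsilon)$ with $\sum_i e^{-sn_i}$ arbitrarily small. A small sum forces every $n_i$ to be large. Put $h(E)=\sup_{\varepsilon>0}h(E,\varepsilon)$. This agrees with Bowen's definition by open covers [Pe, §11].

We use the following standard facts.

- **(E1)** Both $h(\cdot,\varepsilon)$ and $h$ are monotone, and their value on a countable union is the supremum of their values on its members. Also $h(fE)=h(E)$, and factor maps do not increase $h$. If $K$ is compact and invariant, then $h(K)$ is its topological entropy, and the entropy of a subset of $K$ can be computed within $K$.
- **(E2)** In a subshift, $h$ can be computed from covers by cylinders $[w]=\{x:x_0\cdots x_{|w|-1}=w\}$, with weights $e^{-s|w|}$.
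- **(E3)** If $\mu$ is an invariant probability measure and $\mu(E)=1$, then $h_\mu(f)\le h(E)$ [B1, Theorem 1].
- **(E4)** Call the accumulation points of $\frac1n\sum_{i<n}\delta_{f^ix}$ the *limit measures* of $x$. The set of points having some limit measure of entropy at most $t$ has entropy at most $t$ [B1, Theorem 2].
- **(E5)** If arbitrarily long words avoid a given list of forbidden words, then the subshift defined by the list is nonempty. Its entropy is the exponential growth rate of the number of words avoiding the list.

Given an entropy conjugacy, we may replace $X'$ and $Y'$ by $\bigcap_{n\ge0}f^nX'$ and $\bigcap_{n\ge0}g^nY'$. These sets correspond under $\varphi$, and by (E1) the entropies of the complements are unchanged. **From now on we assume $fX'=X'$ and $gY'=Y'$.**

Let $W^s(x)=\{y:d(f^nx,f^ny)\to0 \text{ as } n\to+\infty\}$. Define $W^u(x)$ in the same way with $n\to-\infty$. Put $W^s(E)=\bigcup_{x\in E}W^s(x)$.

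**Lemma 2.1.** $h(W^s(E))=h(E)$.

*Proof.* Fix $\varepsilon>0$. Let $Z_k$ be the set of $y$ for which some $x\in E$ satisfies $d(f^jx,f^jy)<\varepsilon$ for all $j\ge k$. Then $W^s(E)\subset\bigcup_kZ_k$.

Cover $X$ by a finite number $C_k$ of balls $B_k(\cdot,\varepsilon)$, and let the balls $B_{n_i}(x_i,\varepsilon)$ cover $E$. Sort the points $y\in Z_k$ by a ball of the first cover containing $y$ and a ball of the second cover containing an associated $x$. Two points in the same class stay within $4\varepsilon$ at times $0\le j<n_i$. So $C_k$ balls $B_{n_i}(\cdot,4\varepsilon)$ for each $i$ suffice to cover $Z_k$. Thus $h(Z_k,4\varepsilon)\le h(E)$, and (E1) finishes the proof. ∎

**Lemma 2.2.** *Let $\Sigma$ be a subshift and $\pi:\Sigma\to X$ an at most $D$-to-one factor map. Then $h(\pi^{-1}E)=h(E)$ for every $E\subset X$.*

*Proof.* Fix $k$. By compactness there is $\varepsilon>0$ such that the preimage of each $\varepsilon$-ball meets at most $D$ cylinders of length $k$. Then $\pi^{-1}B_n(x,\varepsilon)$ meets at most $D^{\lceil n/k\rceil}$ cylinders of length $n$. Hence $h(\pi^{-1}E)\le h(E)+(\log D)/k$. Let $k\to\infty$. The reverse inequality is in (E1). ∎

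## 3. Avoiding a small set

A *model system* is a mixing edge shift of positive entropy or a hyperbolic toral automorphism. By Markov partitions, every model system is a bounded-to-one factor of a mixing edge shift [B2].

The next proposition is a form of a theorem of Dolgopyat [D]. We prove it by a counting argument of the kind used in [Pa, R].

**Proposition 3.1.** *Let $X$ be a model system and let $h(E)<s<h(X)$. There is a compact invariant set $K$ with $K\cap E=\varnothing$ and $h(K)\ge s$.*

*Proof.* By Lemma 2.2 we may assume $X=X_A$. By (E1) we may assume $\sigma E=E$, where $\sigma$ is the shift.

Fix a vertex $v$. Choose $m$ so that $Q=A^m(v,v)$ exceeds $\beta=e^{ms}$. Regard the $Q$ loops of length $m$ at $v$ as a new alphabet.

Cover $E$ by cylinders $[u]$ with $|u|\ge m$ and $\sum_u e^{-s|u|}<(Q-\beta)/\beta^2$. Truncate each $u$ to length $m\lfloor |u|/m\rfloor$, and keep the truncations that are concatenations of our loops. They form a list $\mathcal F$ of nonempty words over the new alphabet. Measuring length in that alphabet, we have
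$$\sum_{w\in\mathcal F}\beta^{1-|w|}\le Q-\beta .$$

Let $a_n$ count the words of length $n$ over the new alphabet with no subword in $\mathcal F$, so that $a_0=1$. We prove $a_{n+1}\ge\beta a_n$ by induction. If appending a letter to such a word creates an occurrence of some $w\in\mathcal F$, then that occurrence is a suffix. The induction hypothesis gives $a_{n+1-|w|}\le\beta^{1-|w|}a_n$. Therefore
$$a_{n+1}\ \ge\ Qa_n-\sum_{w\in\mathcal F,\ |w|\le n+1}a_{n+1-|w|}\ \ge\ \beta a_n .$$

By (E5), the subshift forbidding $\mathcal F$ has entropy at least $ms$. View it as a compact $\sigma^m$-invariant set $Z\subset X_A$, with loops starting at multiples of $m$. It misses every cylinder $[u]$ of the cover, so it misses $E$. Take $K=\bigcup_{j=0}^{m-1}\sigma^jZ$. ∎

## 4. Measures on leaves

Give $W^s(q)$ and $W^u(q)$ the *leaf topologies*, defined respectively by the metrics
$$d^+(x,y)=\sup_{n\ge0}d(f^nx,f^ny),\qquad d^-(x,y)=\sup_{n\le0}d(f^nx,f^ny).$$
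Put $\mathcal H_n(q)=W^u(q)\cap f^{-n}W^s(q)$.

The measures in the next lemma are the classical Parry and Lebesgue leaf measures. Part (b) is a standard equidistribution statement; compare [KP].

**Lemma 4.1.** *Let $(X,f)$ be a model system of entropy $\log\lambda$, and let $q\in X$. The leaves $W^u(q)$ and $W^s(q)$ are locally compact and separable. They carry fully supported Radon measures $\mu^u,\mu^s$ such that:*

*(a) If $E\subset X$ is small, then $E\cap W^u(q)$ is $\mu^u$-null.*

*(b) For $a\in C_c(W^u(q))$ and $\psi\in C_c(W^s(q))$, the following sums have finitely many nonzero terms, and*
$$\lim_{n\to\infty}\lambda^{-n}\sum_{z\in\mathcal H_n(q)}a(z)\,\psi(f^nz)=\int a\,d\mu^u\int\psi\,d\mu^s .$$

*(c) If $X=X_A$, the $\mu^s$-measures of the compact open subsets of $W^s(q)$ generate the additive group $M(A)$.*

*Proof for edge shifts.* Let $r$ be the right Perron eigenvector with $\ell\cdot r=1$. Then $\lambda^{-n}A^n(u,v)\to r_u\ell_v$. Write $i(e)$ for the initial vertex of an edge $e$.

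The leaf topologies have countable bases of compact open sets
$$U(x,j)=\{z:z_n=x_n\text{ for }n<j\},\qquad V(y,k)=\{z:z_n=y_n\text{ for }n\ge-k\},$$
where $x\in W^u(q)$, $y\in W^s(q)$ and $j,k\ge0$. Set
$$\mu^u(U(x,j))=\lambda^{-j}r_{i(x_j)},\qquad \mu^s(V(y,k))=\lambda^{-k}\ell_{i(y_{-k})}.$$
The eigenvector equations say that these values are additive under subdivision. So they define Radon measures.

The set $U(x,0)\cap[w]$ has measure at most $\lambda^{-|w|}\max_v r_v$. With (E2), this gives (a).

For $n>j+k$, the set $U(x,j)\cap\sigma^{-n}V(y,k)$ has exactly $A^{n-j-k}(i(x_j),i(y_{-k}))$ elements. This gives (b) for indicators of basic sets. The general case follows by uniform approximation with supports in a fixed compact set.

Every compact open subset of $W^s(q)$ is a finite disjoint union of sets $V(y,k)$. Since $A$ is primitive, for each $k$ every vertex occurs as $i(y_{-k})$ for some $y\in W^s(q)$. This gives (c).

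*Proof for a toral automorphism $T$.* Write $\mathbb R^d=E^u\oplus E^s$, so that $\lambda=|\det T|_{E^u}|$. The leaves are injectively immersed copies $q+E^u$ and $q+E^s$ of these spaces, with their Euclidean topologies. Take Lebesgue measures on them whose product is Lebesgue measure on $\mathbb R^d$.

Let $\varepsilon$ be small and fix an unstable disc of diameter less than $\varepsilon$. Two points of the disc that lie in one ball $B_n(x,\varepsilon)$ differ by a vector $u\in E^u$ with $|T^{n-1}u|<2\varepsilon$. So the ball meets the disc in measure $O(\lambda^{-n})$. This gives (a).

For (b), approximation lets us assume that $a$ and $\psi$ are smooth. Regard them as functions on $E^u$ and $E^s$. For $u\in E^u$ and $v\in E^s$, the equation $T^n(q+u)=q+v$ holds on the torus exactly when $w=T^nu-v$ lies in the coset $\mathbb Z^d+q-T^nq$. So the sum in (b) is the sum of $a(T^{-n}w^u)\psi(-w^s)$ over this coset.

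View each $k\in\mathbb Z^d$ as a linear functional. By Poisson summation, $\lambda^{-n}$ times the sum equals
$$\sum_{k\in\mathbb Z^d}\omega_{n,k}\ \hat a\big(k\circ T^n|_{E^u}\big)\ \hat\psi\big(-k|_{E^s}\big),\qquad |\omega_{n,k}|=1,\quad \omega_{n,0}=1 .$$

A nonzero $k\in\mathbb Z^d$ vanishes on neither $E^u$ nor $E^s$. Otherwise the nonzero integer functionals $k\circ T^n$ would tend to $0$ as $n\to+\infty$ or as $n\to-\infty$. Hence every term with $k\ne0$ tends to $0$.

Moreover, $\|k\circ T^n|_{E^u}\|\ge c\,\|k|_{E^u}\|$ with $c>0$ independent of $n\ge 0$, and $\hat a,\hat\psi$ decay rapidly. By dominated convergence only the term $k=0$ survives. ∎

## 5. Rigidity on a stable leaf

**Theorem 5.1.** *Let $\varphi:X'\to Y'$ be an entropy conjugacy between model systems $(X,f)$ and $(Y,g)$. There are $q\in X'$ and $c>0$ such that $W^s(q)\subset X'$, the map $\varphi$ is a homeomorphism from $W^s(q)$ onto $W^s(\varphi q)$ in the leaf topologies, and*
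$$\mu^s(\varphi V)=c\,\mu^s(V)\quad\text{for all Borel sets }V\subset W^s(q).$$

*Proof.* Put $E=X\setminus X'$ and $F=Y\setminus Y'$. Let $\log\lambda$ be the common entropy of $X$ and $Y$.

**Step 1: choice of $q$.** Proposition 3.1 gives a compact invariant set $K\subset X'$ with
$$h(K)>\max\{h(E),h(F)\}.$$
The restriction $\varphi:K\to\varphi K$ is a conjugacy of compact systems. By Lemma 2.1 and (E1), both $K\cap W^s(E)$ and $K\cap\varphi^{-1}(W^s(F))$ have entropy less than $h(K)$. Choose $q\in K$ outside these two sets, and put $p=\varphi q$. Then
$$W^s(q)\subset X',\qquad W^s(p)\subset Y'. \tag{1}$$

**Step 2: the leaves correspond.** Let $C\subset X'$ be compact. Since $\varphi$ is continuous at each point of $C$, for every $\varepsilon>0$ there is $\delta>0$ such that
$$x\in C,\ \ x'\in X',\ \ d(x,x')<\delta\quad\Longrightarrow\quad d(\varphi x,\varphi x')<\varepsilon. \tag{2}$$

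Let $z\in W^s(q)$. The forward orbit of $z$ approaches $K$, so $C=K\cup\{f^nz:n\ge0\}$ is a compact subset of $X'$. Applying (2) to the pairs $(f^nz,f^nq)$ for large $n$ shows that $\varphi z\in W^s(p)$. Applying it to the pairs $(f^nz,f^nz')$ for $n\ge0$ shows that $d^+(z,z')<\delta$ implies $d^+(\varphi z,\varphi z')\le\varepsilon$.

The same argument applies to $\varphi^{-1}$, with $\varphi K$ in place of $K$. It also applies in backward time, to points of $W^u(q)\cap X'$ and $W^u(p)\cap Y'$. Thus $\varphi$ gives homeomorphisms, in the leaf topologies,
$$W^s(q)\to W^s(p),\qquad W^u(q)\cap X'\to D:=W^u(p)\cap Y' .$$

By (1) and invariance, $\mathcal H_n(q)\subset X'$ and $\mathcal H_n(p)\subset D$. Consequently
$$\varphi\text{ maps }\mathcal H_n(q)\text{ bijectively onto }\mathcal H_n(p)\text{ for every }n. \tag{3}$$

**Step 3: a test function on the unstable leaf.** Let $L$ be a compact neighbourhood of $p$ in $W^u(p)$. By continuity at $q$, we can choose $a\in C_c(W^u(q))$ with $a\ge0$, $a(q)>0$ and $\varphi(X'\cap\operatorname{supp}a)\subset L$. The function $b=a\circ\varphi^{-1}$ is bounded and continuous on $D$, and it vanishes outside $L$.

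By Lemma 4.1(a), $D$ has full measure in $W^u(p)$. In particular it is dense. For $y\in W^u(p)$ define
$$b^*(y)=\lim_{r\downarrow0}\ \sup\{b(y'):y'\in D,\ d^-(y,y')<r\},$$
and define $b_*$ with the infimum in place of the supremum. These functions are bounded and nonnegative, vanish outside $L$, and equal $b$ on $D$. The function $b^*$ is upper semicontinuous and $b_*$ is lower semicontinuous.

**Step 4: counting.** Take $\psi\in C_c(W^s(q))$ with $\psi\ge0$. By Step 2, $\psi'=\psi\circ\varphi^{-1}$ belongs to $C_c(W^s(p))$. Lemma 4.1(b) says that the measures
$$\nu_n=\lambda^{-n}\sum_{y\in\mathcal H_n(p)}\psi'(g^ny)\,\delta_y$$
converge vaguely on $W^u(p)$ to $\nu=\big(\int\psi'\,d\mu^s\big)\mu^u$.

All the $\nu_n$, and also $\nu$, are carried by $D$. Semicontinuity therefore gives
$$\int b\,d\nu=\int b_*\,d\nu\le\liminf_n\int b\,d\nu_n\le\limsup_n\int b\,d\nu_n\le\int b^*\,d\nu=\int b\,d\nu .$$

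On the other hand, (3) gives
$$\int b\,d\nu_n=\lambda^{-n}\sum_{z\in\mathcal H_n(q)}a(z)\psi(f^nz).$$
Apply Lemma 4.1(b) in $X$ and compare the limits:
$$\int a\,d\mu^u\int\psi\,d\mu^s=\int b\,d\mu^u\int\psi\circ\varphi^{-1}\,d\mu^s .$$
The left side is positive when $\psi\neq0$, so $\int b\,d\mu^u>0$. The functions $a$ and $b$ do not depend on $\psi$. The theorem follows with $c=\int a\,d\mu^u\big/\int b\,d\mu^u$. ∎

### Proof of Theorem A

Suppose that $X_A$ and $X_B$ are entropy-conjugate. Then their entropies agree. The homeomorphism of Theorem 5.1 matches the compact open subsets of two stable leaves and multiplies their measures by $c$. Lemma 4.1(c) gives $M(B)=cM(A)$. The converse is [BBM, Theorem 1].

For the examples, let $\gamma=(1+\sqrt5)/2$ and let $F_n$ be the Fibonacci numbers, so that $\gamma^n=F_n\gamma+F_{n-1}$. Fix $n\ge2$. For each positive divisor $k$ of $F_n$, put
$$A_k=\begin{pmatrix}F_{n+1}&F_n/k\\ kF_n&F_{n-1}\end{pmatrix}.$$
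This is a positive integer matrix of determinant $\pm1$, and
$$(k\gamma,\,1)\,A_k=\gamma^n\,(k\gamma,\,1).$$
So $X_{A_k}$ is mixing and has entropy $n\log\gamma$.

Since $A_k$ is invertible over $\mathbb Z$, the group $\mathbb Z+k\gamma\mathbb Z$ is closed under multiplication by $\gamma^{\pm n}$. Hence
$$M(A_k)=\mathbb Z+k\gamma\,\mathbb Z .$$
This is a ring with identity, because $(k\gamma)^2=k(k\gamma)+k^2$.

The multiplier ring $\{t\in\mathbb R:tM\subset M\}$ of a subgroup $M\subset\mathbb R$ is unchanged when $M$ is scaled. It equals $M$ when $M$ is a ring with identity. The rings $M(A_k)$ are distinct, so no two of them are proportional. Thus no two of the shifts $X_{A_k}$ are entropy-conjugate.

The case $n=3$ gives the two matrices in the statement. Every positive integer divides some $F_n$ with $n\ge2$, so the families can be made arbitrarily large. ∎

## 6. Proof of Theorem D

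Theorem 5.1 gives a homeomorphism between a stable leaf of $T$ and a stable leaf of $S$. So the stable space of $S$ is also one-dimensional.

A homeomorphism of $\mathbb R$ that multiplies Lebesgue measure by a constant is affine. Hence there are nonzero stable vectors $v,v'$ with
$$\varphi(q+tv)=\varphi(q)+tv'\qquad(t\in\mathbb R).$$
As shown in §4, the map $k\mapsto k\cdot v$ is injective on $\mathbb Z^d$. In particular the line $q+\mathbb Rv$ is dense. Continuity of $\varphi$ now gives
$$\varphi(x+tv)=\varphi(x)+tv'\quad\text{whenever }x,\ x+tv\in X'. \tag{4}$$
By Lemma 4.1(a) and Fubini's theorem, $X'$ has full Haar measure.

Let $\chi$ be a character of the target torus, and put $G=\chi\circ\varphi$. By (4), for each $t$ we have $G(x+tv)=\chi(tv')G(x)$ almost everywhere. If $\hat G(k)\neq0$, it follows that $e^{2\pi i t\,k\cdot v}=\chi(tv')$ for all $t$. At most one $k$ satisfies this. So $G$ is almost everywhere a constant multiple of a character.

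Applying this to the coordinate characters shows that $\varphi$ agrees almost everywhere with an affine map $\Phi$. By continuity, it agrees with $\Phi$ on its whole domain, including any points discarded in §2.

Likewise $\varphi^{-1}$ extends to an affine map. The two extensions are mutually inverse on dense sets, hence everywhere. For the same reason $\Phi T=S\Phi$. The linear part of $\Phi$ is an invertible integer matrix conjugating $T$ to $S$. ∎

## 7. The joint system and transitivity

To compose two entropy conjugacies, we need to know that they carry small sets to small sets. This is not formal, because they need not be uniformly continuous.

**Theorem 7.1.** *Let $\varphi:X'\to Y'$ be an entropy conjugacy between systems $(X,f)$ and $(Y,g)$ of entropy $h_0\in(0,\infty]$. Put $s=h(X\setminus X')$. If $N\subset Y'$ and $t=h(N)<h_0$, then*
$$h(\varphi^{-1}N)\ \le\ s+t-\frac{st}{h_0}\ <\ h_0 .$$
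*Here $st/h_0$ means $0$ if $h_0=\infty$.*

We first prove a relative version of (E4). Related inequalities, with topological fibre entropy, appear in [OZ].

Let $\tau=f\times g$, and let $\pi_X,\pi_Y$ be the projections of $X\times Y$. For a finite Borel partition $P$ of $X$, put $P^k=\bigvee_{i=0}^{k-1}f^{-i}P$. Write $P^k(x)$ for the atom containing $x$. Write $H_\rho(P^k\mid Y)$ for the conditional entropy of $P^k$ given the second coordinate.

**Lemma 7.2.** *Let $Z\subset X\times Y$ and $0\le\kappa<\infty$. Suppose that every limit measure $\rho$ of every point of $Z$ satisfies*
$$\limsup_{k\to\infty}\tfrac1kH_\rho(P^k\mid Y)\le\kappa$$
*for all finite Borel partitions $P$ of $X$. Then $h(\pi_XZ)\le h(\pi_YZ)+\kappa$.*

*Proof.* Fix $\delta,\eta>0$, and let $\rho$ be one of these limit measures. Choose $P$ whose atoms have diameter less than $\delta$ and $\pi_X\rho$-null boundaries. Choose $k$ with $H_\rho(P^k\mid Y)<k(\kappa+\eta)$.

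There are strictly positive probability vectors $p(\cdot\mid y)$ on $P^k$, continuous in $y$, such that the function
$$I(x,y)=-\log p(P^k(x)\mid y)$$
satisfies $\int I\,d\rho<k(\kappa+\eta)$. To obtain them, approximate the true conditional probability vector in measure by a continuous one, and mix it with a small fixed multiple of the uniform vector.

The function $I$ is bounded and continuous $\rho$-almost everywhere. So there is a continuous $J\ge I$ with $\int J\,d\rho<k(\kappa+\eta)$. Call $(P,k,p,J)$ a *code*. Its *domain* is the open set of probability measures $\rho'$ with $\int J\,d\rho'<k(\kappa+\eta)$.

By second countability, countably many domains cover all the limit measures of points of $Z$. The limit measures of a single point form a compact set. So its empirical measures eventually lie in a finite union of these domains.

We will bound $h(\pi_XZ,\delta)$. By (E1) we may split $Z$ into countably many pieces. We may thus assume that, for one finite family of codes and one $n_0$, every empirical measure of length $n\ge n_0$ of a point of $Z$ lies in the domain of a code in the family. Choose $\varepsilon>0$ such that, for all these codes and all atoms $a$,
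$$d(y,y')<\varepsilon\quad\Longrightarrow\quad|\log p(a\mid y)-\log p(a\mid y')|<\eta .$$

Fix a ball $B_n(y,\varepsilon)\subset Y$ with $n\ge n_0$. Let $z=(x,y')\in Z$ with $y'$ in this ball. For one of the codes,
$$\sum_{i=0}^{n-1}I(\tau^iz)<nk(\kappa+\eta).$$
Hence, for some residue $j$, the sum over $\Lambda=\{0\le i<n:i\equiv j \bmod k\}$ is less than $n(\kappa+\eta)$. Putting $a_i=P^k(f^ix)$, we get
$$\prod_{i\in\Lambda}p(a_i\mid g^iy)>e^{-n(\kappa+2\eta)} .$$

For a fixed code and residue, these products sum to $1$ over all sequences $(a_i)_{i\in\Lambda}$. So at most $e^{n(\kappa+2\eta)}$ sequences occur. Such a sequence, together with $P^k(x)$, determines $P^n(x)$. Each atom of $P^n$ lies in a ball $B_n(\cdot,\delta)$.

Therefore $\pi_X\big(Z\cap\pi_Y^{-1}B_n(y,\varepsilon)\big)$ is covered by at most $Ce^{n(\kappa+2\eta)}$ balls $B_n(\cdot,\delta)$, where $C$ depends only on the finite family of codes. Applying this to covers of $\pi_YZ$ gives
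$$h(\pi_XZ,\delta)\le h(\pi_YZ)+\kappa+2\eta .$$
Let $\eta$ and $\delta$ tend to $0$. ∎

*Proof of Theorem 7.1.* Let $\Gamma$ be the graph of $\varphi$, and let $R$ be its closure in $X\times Y$. The joint system $(R,\tau)$ is compact. Continuity of $\varphi$ and $\varphi^{-1}$ gives
$$\Gamma=R\cap\pi_X^{-1}X'=R\cap\pi_Y^{-1}Y' . \tag{5}$$

Let $\rho$ be an invariant probability measure on $R$, and put $\alpha=\rho(\Gamma)$. Write $\rho=\alpha\rho_0+(1-\alpha)\rho_1$, where $\rho_0$ and $\rho_1$ are invariant probability measures on $\Gamma$ and $R\setminus\Gamma$. Terms of weight zero are omitted.

By (5), the measure $\pi_X\rho_1$ is carried by $X\setminus X'$. By (E3), its entropy is at most $s$. Since entropy is affine, for finite $h_0$ we obtain
$$h_{\pi_X\rho}(f)\le\alpha h_0+(1-\alpha)s . \tag{6}$$

Again by (5), the second coordinate decides whether a point of $R$ lies in $\Gamma$. On $\Gamma$ it also determines the first coordinate. Hence
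$$H_\rho(P^k\mid Y)=(1-\alpha)H_{\rho_1}(P^k\mid Y)\le(1-\alpha)H_{\pi_X\rho_1}(P^k),$$
and so
$$\limsup_{k\to\infty}\tfrac1kH_\rho(P^k\mid Y)\le(1-\alpha)s . \tag{7}$$

Put $Z=\Gamma\cap\pi_Y^{-1}N$, so that $\pi_XZ=\varphi^{-1}N$. If $h_0=\infty$, then (7) and Lemma 7.2 give $h(\pi_XZ)\le t+s$, as required.

Suppose $h_0<\infty$, and put $\theta=t/h_0$. Let $Z_1$ consist of the points of $Z$ having a limit measure $\rho$ with $\rho(\Gamma)\le\theta$. Since $s<h_0$, inequality (6) and (E4) give
$$h(\pi_XZ_1)\le\theta h_0+(1-\theta)s=t+(1-\theta)s .$$
Every limit measure of a point of $Z\setminus Z_1$ has $\rho(\Gamma)>\theta$. So (7) and Lemma 7.2 give
$$h(\pi_X(Z\setminus Z_1))\le t+(1-\theta)s .$$
Finally,
$$t+(1-\theta)s=s+t-\frac{st}{h_0}=h_0-\frac{(h_0-s)(h_0-t)}{h_0}<h_0 .\qquad∎$$

### Proof of Theorem B

Reflexivity and symmetry are clear. Let $\varphi:X'\to Y'$ and $\psi:Y''\to W'$ be entropy conjugacies from $X$ to $Y$ and from $Y$ to $W$. Put $Y^*=Y'\cap Y''$.

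The map $\psi\varphi$ is an equivariant homeomorphism between the invariant Borel sets $\varphi^{-1}Y^*$ and $\psi Y^*$. Their complements are
$$(X\setminus X')\cup\varphi^{-1}(Y'\setminus Y'')\qquad\text{and}\qquad(W\setminus W')\cup\psi(Y''\setminus Y').$$
Both are small, by Theorem 7.1 applied to $\varphi$ and to $\psi^{-1}$. ∎

### Proof of Corollary C

Let $S$ be a mixing sofic shift of positive entropy. Its left Fischer cover $\pi:X_A\to S$ is a labelling of an irreducible graph with two properties [LM, §3.3, with left and right exchanged]:

- Edges ending at the same vertex have distinct labels.
- There is a word $w$ of $S$ such that all paths labelled $w$ start at the same vertex.

The first property makes $\pi$ bounded-to-one. Since $S$ is mixing, it contains words $wuw$ of all large lengths. The second property then gives loops of all large lengths, so $A$ is primitive.

Let $S'$ be the set of points in which $w$ occurs at infinitely many positive positions. An occurrence of $w$ in $y$ at a position $j>k$ determines the vertex of any lift at time $j$. Reading backwards, the word $y_k\cdots y_{j+|w|-1}$ determines the edge of the lift at time $k$. So $\pi:\pi^{-1}S'\to S'$ is a homeomorphism.

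Forbidding $w$ strictly lowers the entropy of $S$ [LM, Corollary 4.4.9]. By (E1), (E2) and (E5), the set $S\setminus S'$ is small. Its preimage is small by Lemma 2.2. Thus $S$ is entropy-conjugate to $X_A$; this is the coding-word argument of [BBM, KM]. Theorems A and B now give the corollary. ∎

## References

[AM] R. Adler, B. Marcus, *Topological entropy and equivalence of dynamical systems*, Mem. Amer. Math. Soc. 219 (1979).

[B1] R. Bowen, *Topological entropy for noncompact sets*, Trans. Amer. Math. Soc. 184 (1973), 125–136.

[B2] R. Bowen, *Markov partitions for Axiom A diffeomorphisms*, and *Markov partitions and minimal sets for Axiom A diffeomorphisms*, Amer. J. Math. 92 (1970), 725–747 and 907–918.

[BBM] M. Boyle, J. Buzzi, K. McGoff, *Bowen's entropy-conjugacy conjecture is true up to finite index*, Proc. Amer. Math. Soc. 143 (2015); arXiv:1310.2740.

[BMT] M. Boyle, B. Marcus, P. Trow, *Resolving maps and the dimension group for shifts of finite type*, Mem. Amer. Math. Soc. 377 (1987).

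[D] D. Dolgopyat, *Bounded orbits of Anosov flows*, Duke Math. J. 87 (1997), 87–114.

[KM] J. P. Kelly, K. McGoff, *Entropy conjugacy for Markov multi-maps of the interval*, arXiv:1910.00568.

[KP] D. B. Killough, I. F. Putnam, *Bowen measure from heteroclinic points*, Canad. J. Math. 64 (2012).

[LM] D. Lind, B. Marcus, *An Introduction to Symbolic Dynamics and Coding*, Cambridge University Press, 1995.

[OZ] P. Oprocha, G. Zhang, *Dimensional entropy over sets and fibres*, Nonlinearity 24 (2011).

[Pa] R. Pavlov, *On subshifts with slow forbidden word growth*, arXiv:1912.06315.

[Pe] Ya. Pesin, *Dimension Theory in Dynamical Systems*, University of Chicago Press, 1997.

[R] M. Rosenfeld, *Finding lower bounds on the growth and entropy of subshifts over countable groups*, arXiv:2204.00394.

[S] V. Salo, *Conjugacy of transitive SFTs minus periodic points*, arXiv:2104.09860.
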